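\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{questionu}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\cur}[1]{\mathcal{#1}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\KS}{\mathrm{KS}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\AJ}{\mathrm{AJ}}
\newcommand{\wh}{\widehat}

\title{Kodaira--Spencer complexes and slopes of rigid cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

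\begin{document}

\begin{abstract}
Over the complex numbers, the Hodge filtration on the cohomology of a variation of Hodge structure is bounded by its Kodaira--Spencer complexes, whatever happens at infinity. We prove the analogue in characteristic $p$, with Frobenius slopes in rigid cohomology in place of Hodge numbers. The base need not be proper, and no liftability or tameness is assumed. We deduce a vanishing theorem of Raghunathan type for $\ell$-adic local systems on arbitrary finite covers of $\cur{A}_g$, in every positive characteristic. In particular, on the generic abelian variety of dimension at least four, all Abel--Jacobi invariants come from divisors.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $V$ be a polarisable variation of Hodge structure on a smooth complex variety $X$. The graded pieces of its de Rham complex are complexes of vector bundles, the Kodaira--Spencer complexes of $V$. If those of level greater than $r$ are exact in degrees at most $i$, then $F^{r+1}H^i(X,V)=0$. Indeed, this step of the Hodge filtration lies in the image of the cohomology of the corresponding step of the de Rham complex on $X$. The hypothesis is \'etale local and says nothing about a compactification. This is what makes the principle useful for studying cycles on geometric generic fibres, as in Nori's work \cite{Nor93}.

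In characteristic $p$ one expects the same hypothesis to bound the slopes of Frobenius on rigid cohomology. For a proper base, statements of this kind belong to Ogus' extension of Mazur's theorem to $F$-crystals \cite{Ogu94}. For an open base there are two obstacles. An \'etale cover is usually wildly ramified at infinity, so its cohomology cannot be computed in characteristic zero, even when the family lifts. Moreover, the Kodaira--Spencer complexes are directly related only to convergent cohomology, and rigid cohomology need not inject into convergent cohomology \cite{CD25}.

We show that the expected bound nevertheless holds, in all degrees and for every $p$ (Theorem \ref{main} and Corollary \ref{families}). The idea is to work with cochains rather than cohomology. Exactness of the Kodaira--Spencer complexes lets us replace Dwork's operator $\psi$ by a homotopic operator of smaller $p$-adic norm. The homotopy is a differential operator, so after a small perturbation the new operator still improves overconvergence. A concavity argument then transfers the norm estimate to rigid cohomology.

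Our applications concern the moduli space $\cur{A}_g$. We bound the slopes of the cohomology of the automorphic isocrystals $V_\lambda$, twisted by any overconvergent $F$-isocrystal, on any variety \'etale over the ordinary locus (Corollary \ref{siegel}). Playing slopes against weights gives an $\ell$-adic vanishing theorem on all finite covers of $\cur{A}_g$, however ramified (Theorem \ref{vanishing}). This in turn describes the Abel--Jacobi map of the generic abelian variety (Corollary \ref{cycles}).

Several ideas are borrowed. Bounding slopes of overconvergent cohomology by the norm of an operator on cochains is familiar from the work of Coleman \cite{Col96} and Boxer--Pilloni \cite{BP21}. Cancelling the linear part of a connection is the mechanism behind Faltings' dual BGG complex \cite[Chapter VI]{FC90}. The final use of weights is modelled on \cite{Nor93}. We should also be clear about the scope of the article. We do not know of a place where the slope bound was recorded as a conjecture, and although the bound is proved in all degrees, we obtain $\ell$-adic vanishing only in degree one.

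\subsection*{Notations and conventions}

We fix a perfect field $k$ of characteristic $p>0$, and put $W=W(k)$ and $K=W[1/p]$. The valuation $v$ is normalised by $v(p)=1$. Varieties are separated and of finite type. All $F$-isocrystals are taken with respect to the $p$-power Frobenius, and lifts of Frobenius are semilinear over $W$. A subscript $K$ means that $p$ has been inverted. The letter $\ell$ denotes a prime different from $p$.

\section{Isocrystals and their de Rham complexes}\label{complexes}

If $M$ is an overconvergent $F$-isocrystal on a variety $X$, then $H^i_\rig(X,M)$ is finite dimensional and Frobenius acts bijectively on it \cite{Ked06a}, so its slopes are defined. In this section we describe the complexes which compute it locally.

Call a variety \emph{small} if it is connected and is equipped with a finite \'etale map to $\A^d_k$. Every point of a smooth variety has a small open neighbourhood \cite{Ked05}. Fix a small variety $X$. Its coordinate ring lifts to a finite \'etale algebra $A^\dagger$ over $R^\dagger=W\langle t_1,\ldots,t_d\rangle^\dagger$, which is a free $R^\dagger$-module by the Quillen--Suslin theorem and Nakayama's lemma. Let $\wh{A}$ be its $p$-adic completion.

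We realise $M$ as a finite projective $A^\dagger_K$-module $M^\dagger$ with connection, and put
\[ \wh{M}=M^\dagger\otimes_{A^\dagger}\wh{A},\qquad C^\dagger=M^\dagger\otimes\Omega^\bullet,\qquad \wh{C}=\wh{M}\otimes\Omega^\bullet. \]
The complex $C^\dagger$ computes $H^*_\rig(X,M)$, and $\wh{M}$ realises the underlying convergent isocrystal \cite{LS07}.

For $\epsilon\geq0$ put
\[ w_\epsilon\Big(\sum_u a_ut^u\Big)=\inf_u\big(v(a_u)-\epsilon|u|\big). \]
A series lies in $R^\dagger_K$ if and only if $w_\epsilon>-\infty$ for some $\epsilon>0$. We extend $w_\epsilon$ to $\wh{A}_K$ using an $R^\dagger$-basis $(e_j)$ of $A^\dagger$. We extend it to $\wh{C}$ by writing $C^\dagger$ as a direct summand of a finite free $R^\dagger_K$-module. For fixed $x$, the function $\epsilon\mapsto w_\epsilon(x)$ is non-increasing and concave. We write $\|x\|=p^{-w_0(x)}$, and use the same notation for operator norms.

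A \emph{differential operator} on $C^\dagger$ is a finite sum of composites of $A^\dagger_K$-linear maps and the maps $\nabla_{\partial/\partial t_j}$, and similarly on $\wh{C}$. Every differential operator on $\wh{C}$ is a limit in norm of differential operators on $C^\dagger$. If $D$ is one of the latter, then for each sufficiently small $\epsilon$ there is a constant $c$ such that
\begin{equation}\label{diffop}
w_\epsilon(Dx)\geq w_\epsilon(x)-c\qquad(x\in C^\dagger).
\end{equation}

A Frobenius lift $\sigma$ on $\wh{A}$ is determined by the elements $\sigma(t_j)$, which may be any lifts of $t_j^p$. If they lie in $A^\dagger$, then $\sigma$ preserves $A^\dagger$ \cite{vdP86}, and we call $\sigma$ \emph{overconvergent}. Thus every lift is a $p$-adic limit of overconvergent ones. Each $\sigma$ gives a horizontal $\sigma$-linear map $\Phi=\Phi_\sigma$ on $\wh{M}$ whose linearisation is bijective. It therefore gives an endomorphism $F(m\otimes\omega)=\Phi(m)\otimes\sigma^*\omega$ of $\wh{C}$.

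The map $\sigma$ is finite locally free of degree $p^d$, and has a trace $\Tr:\sigma_*\Omega^\bullet\rightarrow\Omega^\bullet$ \cite[\S8]{MW68}. This is a map of complexes with $\Tr(1)=p^d$. In top degree it is Grothendieck's trace, and it is determined in other degrees by
\[ \Tr(\omega)\wedge\eta=\Tr(\omega\wedge\sigma^*\eta). \]
Hence $\Tr$ modulo $p^n$ depends only on $\sigma$ modulo $p^n$. Since $\sigma^*$ is divisible by $p^{d-j}$ on $\Omega^{d-j}$, we also have
\begin{equation}\label{trace}
\Tr(\Omega^j_{\wh{A}})\subset p^{d-j}\Omega^j_{\wh{A}}.
\end{equation}

\begin{definition}
Dwork's operator $\psi=\psi_\sigma$ is the endomorphism of the complex $\wh{C}$ given by
\[ \psi(\Phi(m)\otimes\omega)=p^{-d}\,m\otimes\Tr(\omega). \]
\end{definition}

We have $\psi F=1$ and $\psi(\sigma(f)x)=f\psi(x)$. If $\sigma$ is overconvergent, then $\psi$ preserves $C^\dagger$ and induces the inverse of Frobenius on $H^*_\rig(X,M)$. The second part of the next lemma goes back to Dwork and Monsky \cite{Mon71}; we prove it in the form that we need.

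\begin{lemma}\label{dwork}
\begin{enumerate}
\item If $\sigma'$ tends to $\sigma$, then $\psi_{\sigma'}$ tends to $\psi_\sigma$ in norm.
\item If $\sigma$ is overconvergent, then for each sufficiently small $\epsilon>0$ there is a constant $c$ such that $w_{p\epsilon}(\psi x)\geq w_\epsilon(x)-c$ for all $x\in C^\dagger$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose generators $m_\alpha$ of $M^\dagger$. By projectivity, there are linear maps $\omega_\alpha:\wh{C}\rightarrow\Omega^\bullet_{\wh{A},K}$ with $x=\sum\Phi_\sigma(m_\alpha)\otimes\omega_\alpha(x)$. If $\sigma$ is overconvergent, they can be chosen over $A^\dagger_K$.

For (1), Taylor's formula gives $\Phi_{\sigma'}(m_\alpha)\rightarrow\Phi_\sigma(m_\alpha)$. So
\[ \psi_{\sigma'}(x)=p^{-d}\sum m_\alpha\otimes\Tr_{\sigma'}(\omega_\alpha(x))+\psi_{\sigma'}(\delta_{\sigma'}x), \]
where $\delta_{\sigma'}$ is linear and tends to zero. The first term tends uniformly to $\psi_\sigma$. The identity shows first that $\|\psi_{\sigma'}\|$ stays bounded, and then that $\psi_{\sigma'}\rightarrow\psi_\sigma$.

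For (2), let $B_\epsilon\subset A^\dagger_K$ be the Banach space on which $w_\epsilon>-\infty$. We claim that for small $\epsilon$ the map
\[ J_\sigma:\bigoplus_{\nu\in\{0,\ldots,p-1\}^d}B_{p\epsilon}\rightarrow B_\epsilon,\qquad (f_\nu)\mapsto\sum t^\nu\sigma(f_\nu) \]
is bijective with bounded inverse. Granting this, expand the coefficients of $\omega_\alpha(x)$ in this way. Then $\psi(x)$ becomes a combination of the finitely many elements $\psi(t^\nu\Phi(m_\alpha)\otimes dt_I)$ of $C^\dagger$, with coefficients satisfying the required estimate.

By concavity, any fixed $f\in A^\dagger$ satisfies $w_\epsilon(f)\geq-O(\epsilon)$. Applying this to the structure constants of $A^\dagger$ gives $w_\epsilon(fg)\geq w_\epsilon(f)+w_\epsilon(g)-O(\epsilon)$, uniformly in $f$ and $g$. Let $\sigma_0$ be the lift with $\sigma_0(t_j)=t_j^p$. By \'etaleness, $(\sigma_0(e_j))$ is again a basis of $A^\dagger$. Hence $J_{\sigma_0}$ is bijective and changes valuations by $O(\epsilon)$.

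Now write $\sigma(t_j)=t_j^p+pu_j$ with $u_j\in A^\dagger$. Both $pu_j$ and $\sigma(e_j)-\sigma_0(e_j)$ have $w_\epsilon\geq1-O(\epsilon)$. Expanding $\sigma(t^ue_j)$ by the binomial theorem gives
\[ w_\epsilon(\sigma(f)-\sigma_0(f))\geq w_{p\epsilon}(f)+1-O(\epsilon). \]
So $J_{\sigma_0}^{-1}J_\sigma$ differs from the identity by a strict contraction when $\epsilon$ is small, which proves the claim.
\end{proof}

\section{Kodaira--Spencer complexes}\label{ks}

An $F$-isocrystal does not come with a Hodge filtration, and we will use two substitutes for one. The first is integral and exists for geometric families. The second is rational and exists on the ordinary locus of $\cur{A}_g$.

Let $X$ be smooth and affine, let $\wh{A}$ be a smooth $p$-adically complete lift of its coordinate ring, and let $\sigma$ be a Frobenius lift on $\wh{A}$. We do not require $\sigma$, or any of the following data, to be overconvergent.

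\begin{definition}\label{gradings}
A \emph{Hodge grading} of $M$ is a finite projective $\wh{A}$-lattice $\cur{M}\subset\wh{M}$, together with a decomposition $\cur{M}=\bigoplus_{a\in\Z}\cur{M}_a$, such that
\begin{enumerate}
\item[(H1)] the sets $p^{-a}\Phi(\cur{M}_a)$ together generate $\cur{M}$;
\item[(H2)] $\nabla(\cur{M}_a)\subset\bigoplus_b p^{\max(0,a-1-b)}\cur{M}_b\otimes\Omega^1$.
\end{enumerate}
A \emph{splitting of excess $s\in\mathbb{R}$} is a decomposition $\wh{M}=\bigoplus_{a\in\Z}M_a$ of $\wh{A}_K$-modules such that
\begin{enumerate}
\item[(S1)] $\Phi(M_a)\subset M_a$, and the generic slopes of $\Phi$ on $M_a$ are at most $a+s$;
\item[(S2)] $\nabla(M_a)\subset(M_a\oplus M_{a-1})\otimes\Omega^1$.
\end{enumerate}
\end{definition}

We say that $\cur{M}_a\otimes\Omega^j$ and $M_a\otimes\Omega^j$ have \emph{level} $a+j$. In both cases the level-preserving component $\theta$ of $\nabla$ is linear. For a splitting, we obtain the Kodaira--Spencer complexes
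\[ \KS_w=\big[M_w\xrightarrow{\theta}M_{w-1}\otimes\Omega^1\xrightarrow{\theta}M_{w-2}\otimes\Omega^2\rightarrow\cdots\big] \]
of finite projective $\wh{A}_K$-modules, starting in degree zero. For a Hodge grading we define $\KS_w$ in the same way over $\wh{A}/p$, using the modules $\cur{M}_a/p$.

\begin{definition}
A complex of finite projective modules in non-negative degrees is \emph{$i$-split} if its fibre at every maximal ideal is exact in degrees at most $i$.
\end{definition}

This is equivalent to the existence of a linear map $h$ of degree $-1$ with $\theta h+h\theta=1$ in degrees at most $i$. Indeed, a fibrewise injective map of finite projective modules is split injective, and one argues by induction on $i$. The condition is stable under base change and under tensor product with a finite projective module. We use the same term for complexes of vector bundles.

Let us call a smooth projective morphism $f:Y\rightarrow X$ to a smooth variety a \emph{Mazur--Ogus family} if the sheaves $\mathbf{R}^bf_*\Omega^a_{Y/X}$ are locally free, the relative Hodge--de Rham spectral sequence degenerates, and the geometric fibres have torsion-free crystalline cohomology. By \cite[Corollary 6.4]{Laz16}, the convergent push-forward of an overconvergent $F$-isocrystal along a smooth projective morphism is overconvergent. Hence the $n$th relative crystalline cohomology of $f$ comes from an overconvergent $F$-isocrystal $\cur{H}^n$ on $X$, which is unique by \cite{Ked04}.

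\begin{proposition}\label{geometric}
Let $f:Y\rightarrow X$ be a Mazur--Ogus family over a small variety, and let $\sigma(t_j)=t_j^p$. Then $\cur{H}^n$ has a Hodge grading for which $\KS_w$ is the usual complex
\begin{equation}\label{usual}
\mathbf{R}^{n-w}f_*\Omega^w_{Y/X}\rightarrow\mathbf{R}^{n-w+1}f_*\Omega^{w-1}_{Y/X}\otimes\Omega^1_X\rightarrow\cdots.
\end{equation}
\end{proposition}

\begin{remark}
This is a form of Mazur's theorem in families; compare \cite{Ogu94}. We use the Nygaard filtration to avoid any restriction on $n$ in terms of $p$.
\end{remark}

\begin{proof}
Let $\Delta$ be the prismatic cohomology of $Y$ relative to $(\wh{A},(p))$. We use the following facts from \cite[Theorems 1.8 and 15.3]{BS22} and \cite[\S5.2]{BL22}. The complex $N^0=\sigma^*\Delta$ is the crystalline cohomology of $Y/\wh{A}$. Its Frobenius is $\sigma^*\varphi$, for a linear map $\varphi:N^0\rightarrow\Delta$. It has a filtration $N^j$ with compatible exact triangles
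\[ N^{j-1}\xrightarrow{p}N^j\rightarrow\mathbf{R}\Gamma(Y,\Omega^{\geq j}_{Y/X}), \]
where $N^j=N^0$ for $j\leq0$. Finally, the divided Frobenius $\varphi/p^j:N^j\rightarrow\Delta$ is an isomorphism for large $j$.

The de Rham Betti numbers of the fibres equal the generic ranks of the cohomology of the perfect complex $N^0$. So every $H^n(N^0)$ is finite projective and reduces to de Rham cohomology. By degeneration, $H^*(N^0)$ surjects onto $H^*(Y,\Omega^{<j}_{Y/X})$. The triangles
\[ N^0/N^{j-1}\xrightarrow{p}N^0/N^j\rightarrow\mathbf{R}\Gamma(Y,\Omega^{<j}_{Y/X}) \]
then show by induction that $H^*(N^0)$ surjects onto $H^*(N^0/N^j)$. Thus $H^n(N^j)$ is a submodule of $\cur{M}=H^n(N^0)$, and
\[ H^n(N^j)/pH^n(N^{j-1})=\Fil^jH^n_{\mathrm{dR}}(Y/X). \]

Choose a complement to $\Fil^{a+1}$ in $\Fil^a$, and lift it to a projective $\wh{A}$-module $\cur{M}_a$ mapping to $H^n(N^a)$. Then $\cur{M}=\bigoplus\cur{M}_a$ by Nakayama's lemma, and $H^n(N^j)=\sum_ap^{\max(0,j-a)}\cur{M}_a$ by induction on $j$. Taking $j$ large gives $H^n(\Delta)=\sum p^{-a}\varphi(\cur{M}_a)$. Pulling back by $\sigma$ gives (H1).

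Since $\Phi$ is horizontal, (H1) implies that $\bigoplus p^{-a}\sigma^*\cur{M}_a$ is stable under the pulled back connection. For $b\neq a$, let $\sum_jG_j\,dt_j$ be the component of $\nabla$ from $\cur{M}_a$ to $\cur{M}_b$. Its pullback is $\sum_jpt_j^{p-1}\sigma(G_j)\,dt_j$, and this must be divisible by $p^{a-b}$. So $G_j$ is divisible by $p^{a-1-b}$, which is (H2). By construction, $\theta$ reduces to the graded Gauss--Manin connection.
\end{proof}

We can now state the problem from the introduction precisely.

\begin{questionu}
Let $f:Y\rightarrow X$ be a Mazur--Ogus family, and suppose that the complexes \eqref{usual} are $i$-split for all $w>r$, where $r$ is an integer. Are the slopes of $H^i_\rig(X,\cur{H}^n)$ at most $r$?
\end{questionu}

\section{Previously known results}

For an arbitrary base, the basic estimate makes no use of the connection. The following is the Poincar\'e dual of a bound of Kedlaya.

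\begin{theorem}[\cite{Ked06b}, Theorem 5.4.1]\label{ked}
Let $X$ be smooth over a finite field, and let $M$ be an overconvergent $F$-isocrystal on $X$ whose slopes at all points are at most $b$. Then the slopes of $H^i_\rig(X,M)$ are at most $b+i$.
\end{theorem}

Ogus \cite{Ogu94} compares the Newton polygon of the cohomology of an $F$-crystal with the cohomology of its Kodaira--Spencer complexes, over a proper and (logarithmically) smooth base. To apply this to an open variety, one needs a good compactification, an extension of the crystal, and control of the complexes along the boundary. The hypothesis of the Question provides none of these.

For automorphic coefficients on Shimura varieties, slope bounds which take the Kodaira--Spencer map into account occur in \cite{Col96} and \cite{BP21}. They concern Hecke operators, and so do not apply to an arbitrary variety \'etale over the special fibre, or to a twist by an arbitrary isocrystal.

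Over $\mathbb{C}$, Raghunathan's theorem \cite{Rag67} gives $H^1(\Gamma,V)=0$ for $\Gamma\subset\mathrm{Sp}_{2g}(\Z)$ of finite index, $g\geq2$, and $V$ a non-trivial irreducible algebraic representation. The complex analogue of Corollary \ref{cycles} goes back to Nori; see \cite{Fak96}. A wildly ramified cover of $\cur{A}_g\otimes\F_p$ need not lift, so these results do not specialise to ours.

\section{Main results}

The first step is to pass from estimates on $\wh{C}$ to rigid cohomology. We keep the notation of \S\ref{complexes}.

\begin{lemma}\label{transfer}
Let $X$ be small, let $\sigma$ be a Frobenius lift on $\wh{A}$, and let $h$ be a differential operator of degree $-1$ on $\wh{C}$. Put $\Pi=1-\nabla h-h\nabla$. Suppose that, for some real number $r$,
\[ \|(\Pi\psi)^n\|=O(p^{nr})\quad\text{on }\wh{C}^{i-1}\text{ and on }\wh{C}^i. \]
Then the slopes of $H^i_\rig(X,M)$ are at most $r$.
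\end{lemma}

\begin{proof}
Suppose that there is a slope $\mu>r$. Choose integers $a$ and $b>0$ with $r<a/b<\mu$, and put $\Theta=p^a(\Pi\psi)^b$. After replacing $(a,b)$ by a multiple, we have $\|\Theta\|<1$ in degrees $i-1$ and $i$. By Lemma \ref{dwork}(1), this inequality survives small changes of $\sigma$ and $h$. We may therefore assume that $\sigma$ is overconvergent and that $h$ is a differential operator on $C^\dagger$. Then $\Theta$ is an endomorphism of $C^\dagger$ which induces $p^aF^{-b}$ on cohomology.

Take $x\neq0$ in the part of $H^i_\rig(X,M)$ of slope $\mu$. On this part $\Theta^{-1}$ has positive slope, so the $W$-span of the vectors $\Theta^{-j}x$, $j\geq0$, is finitely generated. Hence some $\Theta^{-n}x$ is a $W$-linear combination of the preceding ones. Applying $\Theta^n$, we find that
\[ x=Ex,\qquad E=\sum_{j=1}^nc_j\Theta^j,\qquad c_j\in W. \]
The same formula defines an endomorphism $E$ of $C^\dagger$, with $\|E\|<1$ in degrees $i-1$ and $i$. If the cocycle $\omega$ represents $x$, then $(1-E)\omega=\nabla\eta$ for some $\eta\in C^\dagger$ of degree $i-1$. In $\wh{C}$ we therefore have
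\[ \omega=\nabla\Big(\sum_{m\geq0}E^m\eta\Big). \]
It remains to show that this sum lies in $C^\dagger$, since then $x=0$.

By \eqref{diffop} and Lemma \ref{dwork}(2), we can choose $\epsilon>0$ and $c$ such that $w_\epsilon(\eta)>-\infty$ and $w_{p\epsilon}(Ey)\geq w_\epsilon(y)-c$ for all $y\in C^\dagger$. Concavity on the interval $[0,p\epsilon]$ gives
\[ w_\epsilon(E^{m+1}\eta)\geq\frac1p\big(w_\epsilon(E^m\eta)-c\big)+\Big(1-\frac1p\Big)w_0(E^{m+1}\eta). \]
Since $w_0(E^m\eta)\rightarrow\infty$, it follows that $w_\epsilon(E^m\eta)\rightarrow\infty$. So the sum is overconvergent.
\end{proof}

\begin{theorem}\label{main}
Let $M$ be an overconvergent $F$-isocrystal on a smooth variety $X$, let $T$ be a variety \'etale over $X$, and let $i\geq0$ and $r$ be integers.
\begin{enumerate}
\item Suppose that, locally on $X$, there is a Hodge grading of $M$ with $\KS_w$ $i$-split for all $w>r$. Then the slopes of $H^i_\rig(T,M)$ are at most $r$.
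\item Suppose that, locally on $X$, there is a splitting of $M$ of excess $s$ with $\KS_w$ $i$-split for all $w>r$. Then the slopes of $H^i_\rig(T,M)$ are at most $r+s$.
\end{enumerate}
\end{theorem}

\begin{proof}
\'Etale algebras lift uniquely, together with $\sigma$, so both hypotheses pass from $X$ to $T$. They also imply the same hypotheses for $i-1$. Consider the Mayer--Vietoris sequence
\[ H^{i-1}_\rig(U\cap V,M)\rightarrow H^i_\rig(U\cup V,M)\rightarrow H^i_\rig(U,M)\oplus H^i_\rig(V,M). \]
By induction on $i$, and then on the size of an open cover, we may assume that $T=X$ is small and carries the grading or splitting. We now verify the hypothesis of Lemma \ref{transfer}. Note that every power of an operator $1-\nabla h-h\nabla$, with $h$ a differential operator, is again of this form.

(1) Let $\cur{C}=\cur{M}\otimes\Omega^\bullet$, and let $\cur{C}_w$ be its part of level $w$. Condition (H2) says that the component of $\nabla$ from $\cur{C}_w$ to $\cur{C}_{w'}$ is divisible by $p^{\max(0,w-w')}$. Hence, for each integer $e$, the lattice
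\[ L_e=\bigoplus_wp^{-\min(w,e)}\cur{C}_w \]
is a subcomplex of $\wh{C}$. We have $L_{e-1}\subset L_e\subset p^{-e}\cur{C}$. By (H1) and \eqref{trace}, $\psi(\cur{C})\subset\bigoplus_wp^{-w}\cur{C}_w$, and this equals $L_e$ for large $e$.

Now
\[ L_e/L_{e-1}\cong\bigoplus_{w\geq e}\cur{C}_w/p, \]
and on this quotient $\nabla$ is the sum of $\theta$ and terms which raise the level. For each $w>r$, choose a homotopy expressing that $\KS_w$ is $i$-split, and lift it to a linear endomorphism $h$ of $\cur{C}_w$. Put $h=0$ on $\cur{C}_w$ for $w\leq r$. Then $\Pi_1=1-\nabla h-h\nabla$ preserves every $L_e$. For $e>r$, it strictly raises the level on $L_e/L_{e-1}$ in degrees at most $i$, and so is nilpotent there.

Only finitely many of these quotients are non-zero. So some power $\Pi$ of $\Pi_1$ maps every $L_e$ into $L_r\subset p^{-r}\cur{C}$, in degrees at most $i$. Thus $p^r\Pi\psi$ preserves $\cur{C}$ in these degrees, and Lemma \ref{transfer} applies.

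(2) Let $\wh{C}_w$ be the part of level $w$. By (S1), it is preserved by $\psi$. Norms can be computed over the completed fraction field of $\wh{A}$. There the Dieudonn\'e--Manin theorem shows that the inverse of the linearisation of $\Phi^n$ on $M_a$ has norm $O(p^{n(a+s)})$. Together with \eqref{trace}, this gives
\begin{equation}\label{levelnorm}
\|\psi^n\|=O(p^{n(w+s)})\quad\text{on }\wh{C}_w.
\end{equation}
By (S2), $\wh{C}_{>r}=\bigoplus_{w>r}\wh{C}_w$ is a subcomplex, and $\nabla-\theta$ raises the level. Let $h$ be the given homotopy on $\wh{C}_w=\KS_w$ for $w>r$, and zero in the other levels. Then $\Pi_1=1-\nabla h-h\nabla$ is the identity modulo $\wh{C}_{>r}$, and is nilpotent on $\wh{C}_{>r}$ in degrees at most $i$.

Let $\Pi$ be a power of $\Pi_1$ which kills $\wh{C}_{>r}$ in these degrees. Since $\psi(\Pi-1)$ takes values in $\wh{C}_{>r}$, we have $\Pi\psi\Pi=\Pi\psi$, and hence $(\Pi\psi)^n=\Pi\psi^n$. This operator kills the levels $w>r$, so \eqref{levelnorm} shows that its norm is $O(p^{n(r+s)})$. Again Lemma \ref{transfer} applies.
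\end{proof}

Combining part (1) with Proposition \ref{geometric} answers the Question.

\begin{corollary}\label{families}
Let $f:Y\rightarrow X$ be a Mazur--Ogus family, and let $r$ be an integer such that the complexes \eqref{usual} are $i$-split for all $w>r$. Then, for every variety $T$ \'etale over $X$, the slopes of $H^i_\rig(T,\cur{H}^n)$ are at most $r$.
\end{corollary}

We next apply part (2) to abelian varieties. Let $\cur{A}_g$ be the moduli space over $\F_p$ of principally polarised abelian varieties of dimension $g$, with a fixed full level structure of level at least $3$ and prime to $p$. Let $\cur{H}^1$ be the first relative cohomology of the universal family.

For $\lambda=(\lambda_1\geq\cdots\geq\lambda_g\geq0)$ put $|\lambda|=\sum\lambda_j$. Weyl's construction, which applies a Young symmetriser to the common kernel of the symplectic contractions, gives a direct summand $V_\lambda$ of $(\cur{H}^1)^{\otimes|\lambda|}$. Its fibres are the irreducible representation of $\mathrm{Sp}_{2g}$ of highest weight $\lambda$. We write $V_\lambda$ both for the overconvergent $F$-isocrystal and for the lisse $\Q_\ell$-sheaf. They are pure of weight $|\lambda|$, and have the same Frobenius polynomials at closed points, with rational coefficients. Put
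\[ r_i(\lambda)=\max\Big\{\sum_{j\in J}(\lambda_j+g+1-j)\ :\ J\subset\{1,\ldots,g\},\ \sum_{j\in J}(g+1-j)\leq i\Big\}. \]

\begin{corollary}\label{siegel}
Let $T$ be a variety \'etale over the ordinary locus of $\cur{A}_g\otimes k$. Let $L$ be any overconvergent $F$-isocrystal on $T$ whose generic slopes are at most $s$. Then the slopes of $H^i_\rig(T,V_\lambda\otimes L)$ are at most $r_i(\lambda)+s$.
\end{corollary}

\begin{remark}
We have $r_1(\lambda)=\lambda_g+1$. If $\lambda$ has at most $g-i$ non-zero parts, then $r_i(\lambda)=i$, however large $\lambda$ is. The bound given by Theorem \ref{ked} is $|\lambda|+i+s$.
\end{remark}

\begin{proof}
On the formal ordinary locus, division by the canonical subgroup defines a Frobenius lift $\sigma$. The first de Rham cohomology of the universal family is the direct sum of the unit-root part $M_0$, which is horizontal, and the Hodge bundle $M_1$. Both are Lagrangian and stable under $\Phi$, with slopes $0$ and $1$ respectively \cite{Kat81}. This is a splitting of excess $0$. It induces splittings of excess $0$ on tensor powers, and on $V_\lambda$, since permutations and contractions are homogeneous. Placing $L$ in degree $0$, we obtain a splitting of $V_\lambda\otimes L$ of excess $s$. Its Kodaira--Spencer complexes are those of $V_\lambda$ tensored with $\wh{L}$. So it suffices to show that, for $V_\lambda$, the complex $\KS_w$ is $i$-split when $w>r_i(\lambda)$.

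The Kodaira--Spencer isomorphism \cite[Chapter III, \S9]{FC90} identifies each tangent space with the abelian Lie algebra $\mathfrak{n}$ of symmetric maps $M_1\rightarrow M_0$. This is the nilradical of a Siegel parabolic subalgebra. Each fibre of $\bigoplus_w\KS_w$ is thus the Chevalley--Eilenberg complex of $\mathfrak{n}$ with coefficients in $V_\lambda$, over a field of characteristic zero. Take the roots in $\mathfrak{n}$ to be positive. In the standard coordinates, the part of level $w$ is then spanned by the weight vectors whose weights have coordinate sum $|\lambda|-2w$.

Let $\delta=(g,g-1,\ldots,1)$. By Kostant's theorem \cite{Kos61}, $H^m(\mathfrak{n},V_\lambda)$ is the sum of the irreducible $\mathrm{GL}_g$-modules of highest weights $u(\lambda+\delta)-\delta$, where $u$ runs over the minimal coset representatives of length $m$. These representatives correspond to subsets $J\subset\{1,\ldots,g\}$: one negates the coordinates in $J$ and then reorders. The length of $u$ is $\sum_J(g+1-j)$, and $u(\lambda+\delta)-\delta$ has coordinate sum
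\[ |\lambda|-2\sum_{j\in J}(\lambda_j+g+1-j). \]
So all cohomology in degrees at most $i$ has level at most $r_i(\lambda)$, as required.
\end{proof}

To reach $\ell$-adic cohomology we use intersection cohomology. Let $j:T\rightarrow\overline{Z}$ be a smooth dense open subset of an integral projective variety of dimension $d$ over $\F_q$. For a lisse sheaf $\cur{F}$ on $T$, put
\[ \IH^m(\overline{Z},\cur{F})=H^{m-d}(\overline{Z}_{\overline{\F}_q},j_{!*}\cur{F}[d]). \]
For an overconvergent $F$-isocrystal, the same definition makes sense using arithmetic $\cur{D}$-modules \cite{AC18}. The cohomology of $T$ in that theory is rigid cohomology, by \cite{AL22} and Poincar\'e duality. We need the following result, due to Deligne and Gabber in the $\ell$-adic case and to Abe--Caro in the $p$-adic case.

\begin{theorem}[\cite{BBD82}, \cite{Fuj02}, {\cite[\S4]{AC18}}]\label{purity}
If $\cur{F}$ is pure of weight $n$, then $\IH^m(\overline{Z},\cur{F})$ is pure of weight $n+m$. If $\cur{F}$ runs through a compatible system of pure $\ell$-adic and $p$-adic coefficients over a number field $E$, then the characteristic polynomial of Frobenius on $\IH^m(\overline{Z},\cur{F})$ has coefficients in $E$, and is the same for all members of the system.
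\end{theorem}

\begin{lemma}\label{ih}
In both theories, the restriction map from $\IH^1(\overline{Z},\cur{F})$ to the first cohomology of $T$ is injective. It is bijective if $\overline{Z}\setminus T$ has codimension at least two.
\end{lemma}

\begin{proof}
The cone of $j_{!*}\cur{F}[d]\rightarrow\mathbf{R}j_*\cur{F}[d]$ lies in non-negative perverse degrees and is supported on $\overline{Z}\setminus T$. If this set has dimension $e$, the cone has no cohomology in degrees less than $-e$. Now use the long exact sequence in degree $1-d$.
\end{proof}

\begin{theorem}\label{vanishing}
Let $Z$ be a normal, geometrically connected variety over $\F_q$ which is finite and surjective over a connected component of $\cur{A}_g\otimes\F_q$. Let $U$ be its smooth locus. Let $\cur{L}$ be an irreducible lisse $\overline{\Q}_\ell$-sheaf of rank $\rho$ on $U$, with determinant of finite order. If $|\lambda|>2\lambda_g+\rho$, then
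\[ H^1(U_{\overline{\F}_q},V_\lambda\otimes\cur{L})=0. \]
In particular, $H^1(U_{\overline{\F}_q},V_\lambda)=0$ whenever $|\lambda|\geq2\lambda_g+2$.
\end{theorem}

\begin{remark}
The proof uses crystalline companions for $\cur{L}$. They are not needed for the last assertion, or for Corollary \ref{cycles}, where $\cur{L}$ is trivial.
\end{remark}

\begin{proof}
The inequality forces $g\geq2$. Let $\overline{Z}$ be the normalisation in $Z$ of the minimal compactification of $\cur{A}_g$, whose boundary has codimension $g$ \cite[Chapter V]{FC90}. By Lemma \ref{ih}, the group in question is $\IH^1(\overline{Z},V_\lambda\otimes\cur{L})$. This is unchanged by finite universal homeomorphisms. We may therefore replace the function field of $Z$ by its maximal subfield separable over that of $\cur{A}_g$. There is then a dense open subset $T\subset\overline{Z}$ which is \'etale over the ordinary locus, and on which $\cur{L}$ is lisse and irreducible.

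The sheaf $\cur{L}$ is pure of weight zero, and its Frobenius polynomials have coefficients in a number field $E\subset\overline{\Q}$ \cite{Laf02,Del12}. For every embedding $\iota:\overline{\Q}\rightarrow\overline{\Q}_p$, there is an overconvergent $F$-isocrystal $L_\iota$ on $T$, with coefficients in a finite extension of $\Q_p$, whose Frobenius polynomials are the images of those of $\cur{L}$ \cite{Ked20}. By \cite{DK17}, its consecutive generic slopes differ by at most $1$. They sum to zero, so they are all at most $(\rho-1)/2$.

Suppose that $\IH^1(\overline{Z},V_\lambda\otimes\cur{L})\neq0$, and let $\alpha\in\overline{\Q}$ be a Frobenius eigenvalue on it. By Theorem \ref{purity}, $\alpha$ is a Weil number of weight $|\lambda|+1$, and $\iota(\alpha)$ is an eigenvalue on $\IH^1(\overline{Z},V_\lambda\otimes L_\iota)$. By Lemma \ref{ih}, it is also an eigenvalue on $H^1_\rig(T,V_\lambda\otimes L_\iota)$. Forgetting the coefficient field does not change slopes, so Corollary \ref{siegel} gives
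\[ \frac{v(\iota(\alpha))}{v(q)}\leq\lambda_g+1+\frac{\rho-1}{2}<\frac{|\lambda|+1}{2}. \]
This holds for every $\iota$, and hence also for the complex conjugate $\overline{\alpha}$. That contradicts $\alpha\overline{\alpha}=q^{|\lambda|+1}$.
\end{proof}

Finally, let $\Bbbk$ be a finite extension of the function field of a component of $\cur{A}_g\otimes\overline{\F}_p$. Let $B$ be the universal abelian variety over $\Bbbk$, and let $\xi\in\mathrm{CH}^1(B)_\Q$ represent the polarisation. We write
\[ \AJ:\mathrm{CH}^c_{\mathrm{hom}}(B)_\Q\rightarrow H^1_{\mathrm{cont}}\big(\Bbbk,H^{2c-1}(B_{\overline{\Bbbk}},\Q_\ell(c))\big) \]
for the $\ell$-adic Abel--Jacobi map.

\begin{corollary}\label{cycles}
Suppose that $g\geq4$ and $1\leq c\leq g$. For every $z\in\mathrm{CH}^c_{\mathrm{hom}}(B)_\Q$ there is a class $D\in\mathrm{Pic}^0(B)_\Q$ such that $\AJ(z)=\AJ(\xi^{c-1}\cdot D)$.
\end{corollary}

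\begin{proof}
Let $U$ be the smooth locus of the normalisation of $\cur{A}_g\otimes\overline{\F}_p$ in $\Bbbk$; it is defined over a finite field. The closure of $z$ in the abelian scheme over $U$ has a cycle class. By the Leray spectral sequence, $\AJ(z)$ therefore comes from $H^1(U,\bigwedge^{2c-1}\cur{H}^1(c))$.

Up to Tate twists, $\bigwedge^{2c-1}\cur{H}^1$ is the direct sum of $\xi^{c-1}\cur{H}^1$ and of sheaves $V_\lambda$ with $\lambda=(1^m,0^{g-m})$, where $m$ is odd and $3\leq m\leq g$. If $m<g$ then $\lambda_g=0$, and if $m=g$ then $m\geq5$. In both cases $|\lambda|\geq2\lambda_g+2$. By Theorem \ref{vanishing}, $\AJ(z)$ lies in the cohomology of the summand $\xi^{c-1}\cur{H}^1$.

There is an algebraic correspondence $\Lambda$ on $B$ which induces a left inverse to $\xi^{c-1}:H^1\rightarrow H^{2c-1}$ \cite{Kun93}. Put $D=\Lambda_*z$. This is a homologically trivial divisor class, and $\AJ(\xi^{c-1}\cdot D)=\xi^{c-1}\Lambda_*\AJ(z)=\AJ(z)$.
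\end{proof}

\begin{remark}
\begin{enumerate}
\item For $g=3$ the argument misses only $\lambda=(1,1,1)$, which is the summand carrying the class of the Ceresa cycle.
\item Corollary \ref{siegel} holds in every degree, but Lemma \ref{ih} does not. We have not proved an analogue of Theorem \ref{vanishing} in higher degrees.
\end{enumerate}
\end{remark}

\end{document}
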